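# Optimal Pass Elimination for Subadditive Functions in Streaming and Distributed Models

Claude

*Autonomous unpublished manuscript*

## Abstract

The standard algorithms for frequency moments read the stream once. We show that, for coarse approximation, one pass suffices for every function that obeys the triangle inequality. Let $f$ be any norm of the frequency vector or, more generally, any subadditive function of the stream. Suppose that $r$ passes and $s$ bits suffice to $D$-approximate $f$, and put $S=rs$. Then, for every $T$, one pass and $\tilde O(S)\cdot 2^{O(S/T)}$ bits suffice to $O(DT)$-approximate $f$ on streams that are $T$ times shorter. In particular, polylogarithmically many passes are no stronger than one when the space and approximation factor are polylogarithmic. For general norms, such a collapse was known only in the presence of deletions. Our theorem also holds for insertion-only streams, and it lifts one-pass lower bounds to polynomially many passes. The same argument removes annotations from streaming algorithms and makes multi-round protocols on trees one-shot.

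We prove that the exponent $S/T$ is optimal for subadditive functions, and that a polynomial loss in approximation is necessary even for monotone norms. Finally, the direction of the passes matters. We give an order-invariant function for which two-way communication on a line of $m$ players needs $O(\log^4 m)$ bits per edge, while any number of left-to-right passes needs $\Omega(m^{1/5})$.

## 1 Introduction

In the data stream model, a vector $\mathcal X\in\mathbb Z^n$ starts at zero and receives $m$ coordinate updates. An algorithm with little memory must estimate a function of the final vector. The stream is *insertion-only* if all updates are positive, and *turnstile* otherwise. Since the work of Alon, Matias and Szegedy [AMS], the central example has been the moment $F_p=\|\mathcal X\|_p^p$.

In the message passing model, the updates are held by players at the vertices of a graph. The cost of a protocol is the largest number of bits sent over an edge, and the protocol is *one-shot* if each player speaks once. A one-pass streaming algorithm is a one-shot protocol on the line graph.

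Jayaram and Woodruff [JW] gave one-shot protocols for $F_p$, $1<p\le 2$, that use about $\epsilon^{-2}\log d$ bits per edge on a graph of diameter $d$. They concluded that stronger streaming lower bounds would have to be proved on graphs of large diameter. Braverman and Zamir [BZ] have since proved the tight streaming bound for $F_2$. Woodruff, Xie and Zhou [WXZ] have determined the total communication in the coordinator model for $1<p<2$.

These results concern one family of functions. Moreover, lower bounds on the line graph are often proved first for one pass, and extending them to several passes can take substantial work [CCKM, JN, BGLWWZ]. We ask a general question: *is there any norm for which several passes are much more powerful than one?*

**The Role of Deletions.** For turnstile streams, an answer follows from a theorem of Andoni, Krauthgamer and Razenshteyn [AKR]. If two parties can $D$-approximate $\|\mathcal X-\mathcal Y\|$ with $S$ bits of interactive communication, then the norm embeds linearly into $\ell_{1-\epsilon}$ with distortion $O(SD/\epsilon)$. It therefore has a small linear sketch.

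This route is closed for insertion-only streams. For a monotone norm and non-negative inputs, $\|\mathcal X\|+\|\mathcal Y\|$ is already a $2$-approximation of $\|\mathcal X+\mathcal Y\|$, so the two-party problem is trivial. The general results available in this model concern special classes, such as symmetric norms [BBCKY] and coordinate-wise sums [BCWY]. We answer the question for all norms, with or without deletions.

**Subadditive Functions.** Let $\Sigma$ be a finite set of updates. Fix a set of *valid* streams in $\Sigma^*$ that contains the empty stream and is closed under concatenation.

**Definition 1.** A non-negative function $f$ on valid streams is *subadditive* if it vanishes on the empty stream and, for all valid $u,x,w$,
$$f(xw)\le f(x)+f(w),\qquad f(uxw)\ge f(x)-f(u)-f(w).$$
It is *monotone* if also $f(uxw)\ge f(x)$.

Every norm of the frequency vector is subadditive. So are $F_p$ for $p\le1$, matrix rank, maximum matching size, covering numbers, and the length of the longest increasing subsequence.

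### 1.1 Our Contributions

A *$D$-approximation* outputs a value in $[f,Df]$ with probability at least $9/10$. When estimating $f$, we assume that its nonzero values on streams of length $m$ lie in $[1,W]$, where $W\ge4$. The notation $\tilde O$ hides a factor $\log W\log\log W$. The table summarizes the simulations.

| Resource removed | Assumed cost | Cost with one pass or one shot | Loss in approximation |
|---|---|---|---|
| $r$ passes | $s$ bits, $S=rs$ | $\tilde O(S)\cdot2^{O(S/T)}$ | $O(T)$, for any $T$ |
| $h$ bits of annotation | $v$ bits | $\tilde O(hv)$ | $O(h)$ |
| $r$ sweeps of a tree, $b$ bits broadcast | $s$ bits per edge per sweep | $\tilde O(rs)$ | $O(b)$ |

**Theorem 1.** *Let $f$ be subadditive and let $T\ge1$ be an integer. Suppose that $f$ has an $r$-pass, $s$-bit $D$-approximation for streams of length $Tm$, and put $S=rs$. Then, for streams of length $m$:*

1. *For every $\tau\ge0$, a one-pass algorithm distinguishes $f\le\tau$ from $f>2DT\tau$ with probability $2/3$, using $O(S)\cdot2^{O(S/T)}$ bits. If $T\ge32S$, then $S$ bits suffice.*
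2. *There is a one-pass $4DT$-approximation using $\tilde O(S)\cdot2^{O(S/T)}$ bits.*

Suppose $W=\mathrm{poly}(m)$. Theorem 1 shows that if $r$, $s$ and $D$ can all be polylogarithmic on polynomial-length streams, then one pass suffices with polylogarithmic space and approximation. The same holds with $m^{o(1)}$ in place of polylogarithmic. In the contrapositive, the theorem lifts lower bounds.

**Corollary 1.** *Let $f$ be subadditive. Suppose that distinguishing $f\le\tau$ from $f>\Gamma\tau$ in one pass over streams of length $m$ requires $R$ bits. Then every $r$-pass, $s$-bit $D$-approximation for lengths up to $\Gamma m$ satisfies*
$$rs\ge\min\{R,\ \Gamma/(64D)\}.$$

At threshold $\tau=0$ nothing is lost in the approximation, which gives a result about exact problems.

**Corollary 2.** *Let $L$ be a language that contains the empty word and is closed under concatenation, and suppose that $u,w,uxw\in L$ implies $x\in L$. If recognizing $L$ in one pass requires $\Omega(m^c)$ bits for even lengths $m$, then recognizing it in $r$ passes, for all lengths up to $m$, requires $\Omega(m^{c/(1+c)}/r)$ bits.*

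This applies to the word problem of every finitely generated group, whose streaming complexity is studied in [LLTX]. It also applies to well-parenthesized words, where the one-pass bound of [MMN] immediately gives $rs\ge m^{1/3-o(1)}$. The sharp exponent for that language is $1/2$, proved by arguments specific to the problem [CCKM, JN].

The next two theorems use models defined in Section 2.

**Theorem 2.** *Suppose that a subadditive $f$ has an annotated $D$-approximation with $h\ge1$ bits of annotation and $v$ bits of space, for length $32hm$. Then it has a one-pass $O(Dh)$-approximation using $\tilde O(hv)$ bits, for length $m$.*

For example, suppose a norm is the minimum of $2^h$ functions, each of which can be estimated in $v$ bits. Estimating all of them takes $2^hv$ bits. Theorem 2 needs only $\tilde O(hv)$ bits and loses a factor $O(h)$.

**Theorem 3.** *Let $G$ be a rooted tree, and let $G^T$ consist of $T$ copies of $G$ with their roots identified. Let $f$ be a subadditive function of the sum of the inputs. Suppose that an $r$-sweep protocol on $G^{32b}$ gives a $D$-approximation, using $s$ bits per edge per sweep and broadcasting $b\ge1$ bits in total. Then $G$ has a one-shot $O(Db)$-approximation using $\tilde O(rs)$ bits per edge.*

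The trees $G$ and $G^T$ have the same depth, and if $G$ is a star then so is $G^T$. We next show that the loss in Theorem 1 is necessary.

**Theorem 4.** *The following hold for insertion-only streams.*

**(a)** *For $K\ge2$ and $M\ge K^4$, some monotone subadditive function has a $4$-pass $16$-approximation using $O(K\log M)$ bits on streams of length $M^{O(1)}$. Every one-pass algorithm with approximation factor below $K$ needs $\Omega(\sqrt M)$ bits.*

**(b)** *For a prime $q$ and $2\le K\le\sqrt q$, some monotone subadditive function on a universe of size $Kq^3$ has an $O(\log q)$-approximation with $rs=O(K^2\log^3q)$ on streams of length $q^{O(1)}$. Every one-pass algorithm with factor below $K$ needs $\Omega(q/K^2)$ bits.*

**(c)** *For $K\ge8$ a power of two, some monotone norm has a $3$-pass $6$-approximation using $K^{O(1)}$ bits on streams of length $2^{O(K^2)}$. Every one-pass algorithm with factor below $K/4$ needs $2^{\Omega(K)}$ bits.*

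In (a), put $S=\Theta(K\log M)$ and $T=\Theta(K)$. The lower bound is then $2^{\Omega(S/T)}$, matching Theorem 1. Thus a loss of $\Theta(S/\log S)$ is necessary and sufficient for a one-pass simulation in space $\mathrm{poly}(S)$. The updates in (a) and (c) have long names. Part (b) shows that polynomial loss persists over a universe of polynomial size.

Our last result shows that Theorem 1 does not extend to arbitrary protocols on the line graph, even when the order of the updates is irrelevant.

**Theorem 5.** *For infinitely many $m$ there is a monotone subadditive function of the set of items held by $m$ players on a line, with the following properties. A two-way protocol $16$-approximates it with $O(\log^4m)$ bits per edge. Every $r$-pass, $s$-bit $D$-approximation has $rs=\Omega(m^{1/5}/D)$.*

The idea behind Theorem 1 is to surround the input with decoy streams of small value. By subadditivity, the decoys cannot conceal an input of much larger value. The states at the ends of the passes contain only $S$ bits. So if the input is distributed like the decoys, these states say little about it, given the decoys that precede it. We can therefore guess the states in advance and run all passes simultaneously.

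The guess will almost never be consistent with a particular choice of the later decoys, so we do not generate those decoys. Instead we compute the *probability* that they would complete the guessed run, and compare it with its value before the input was read. The ratio is usually at least a constant for a small input, and its expectation is small for a large input.

Our simulations are information-theoretic. They use the minimax theorem and give no bound on running time. Because of the loss in approximation, they do not improve the bounds for $(1\pm\epsilon)$-approximation of $F_p$. We also do not determine the optimal exponent of the loss for norms alone.

### 1.2 Other Related Work

The closest technique is the pass elimination lemma of Guha and McGregor [GM]. It removes one pass from an algorithm that receives many instances followed by a pointer to the relevant one. Our reduction uses no pointer and removes all passes at once. Running passes in parallel from guessed states also appears in [BGLWWZ], where the input to the coin problem is modified to agree with the guess. Our test leaves the input unchanged.

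Combining many instances through the triangle inequality is the first step of [AKR]. Measuring information on a distribution of NO instances goes back to [BJKS], and [MMN] use it for a sequence of streaming instances. That importance sampling needs a number of samples exponential in the relative entropy is a theorem of Chatterjee and Diaconis [CD]. We prove the short version that we need.

Our one-pass lower bounds follow the pattern of the Chain problem of Cormode, Dark and Konrad [CDK]. The first exponential separation between one-directional and two-directional passes concerns well-parenthesized words [MMN, CCKM, JN], where the order of the symbols is essential. Our two-way protocol uses a dyadic decomposition, as does that of [MMN].

### 1.3 Road Map

Section 2 defines the models. Section 3 proves the main lemma. Section 4 applies it to streams, and Section 5 applies it to trees. Section 6 proves Theorem 4, and Section 7 proves Theorem 5.

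## 2 Preliminaries

Logarithms are base two. Algorithms know the length of the stream, have a public random string $\rho$, and may do unrestricted computation. Space is measured between updates, as in the random oracle model of [JW]. By Newman's argument [New], $\rho$ can be replaced non-uniformly by $O(\log(m\log|\Sigma|))$ stored bits, with a small increase in error.

An *$r$-pass, $s$-bit algorithm* passes an $s$-bit state from left to right $r$ times. The first pass starts in a fixed state, and each later pass starts where the previous one ended. The output depends on $\rho$ and the final state. We allow the transition at a position to depend on all states received at that position so far. Thus each position is a player who remembers earlier passes.

An *annotated $D$-approximation* [CCMT] receives an $h$-bit string before making one pass, and either rejects or outputs an estimate. For each stream, some string independent of $\rho$ must lead to an estimate in $[f,Df]$ with probability at least $9/10$. No string may lead to an estimate outside $[f,Df]$ with probability more than $1/10$.

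In an *$r$-sweep protocol* on a rooted tree, each non-root vertex holds a vector from a fixed finite set. In each sweep, every non-root vertex hears from its children and then sends a message to its parent. The root then broadcasts a message of predetermined length. Players remember everything they receive, and the root outputs the answer.

We use Pinsker's inequality in the form
$$\mathrm{TV}(P,Q)^2\le\tfrac{\ln2}{2}\,\mathrm{KL}(P\|Q).$$
We also use a standard reduction from estimation to threshold tests.

**Lemma 1.** *Suppose that for every $\tau\ge0$ a one-pass or one-shot algorithm of cost $c$ distinguishes $f\le\tau$ from $f>\Gamma\tau$ with probability $2/3$. Then there is a $2\Gamma$-approximation of the same type with cost $\tilde O(c)$.*

*Proof.* Run the tests for $\tau\in\{0,1,2,4,\dots,2^{\lceil\log W\rceil}\}$. Repeat each test $O(\log\log W)$ times and take a majority, so that all are correct with probability $9/10$. Output $\Gamma\tau^*$, where $\tau^*$ is the least threshold reported as small. Correctness gives $f\le\Gamma\tau^*$. Some threshold lies in $[f,2f]$, so $\tau^*\le2f$. ∎

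## 3 Sampling Certificates

Let $\mathcal N$ and $\mathcal Y$ be disjoint finite sets. A tuple $\mathbf x=(x_1,\dots,x_T)$ is *small* if all its entries lie in $\mathcal N$. It is *large* if one entry lies in $\mathcal Y$ and the others lie in $\mathcal N$.

**Definition 2.** For $B\ge1$, a *$B$-bit certificate system* consists of a random string $\rho$ and a set $C_\rho(\mathbf x)\subseteq\{0,1\}^B$ of accepted certificates for each tuple, such that
$$\Pr_\rho[C_\rho(\mathbf x)\ne\emptyset]\ge\tfrac9{10}\quad\text{for small }\mathbf x,\qquad \mathbb E_\rho|C_\rho(\mathbf x)|\le\tfrac1{10}\quad\text{for large }\mathbf x.$$

**Definition 3.** Fix $\rho$, a prefix $u\in\mathcal N^{j-1}$ and a certificate $\pi$. A *checker* for $(\rho,u,\pi)$ is a function $\phi$ on $\mathcal N\cup\mathcal Y$ with the following property. For every $w\in\mathcal N^{T-j}$, whether $\pi\in C_\rho(u,x,w)$ depends on $x$ only through $\phi(x)$.

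**Lemma 2.** *Fix a $B$-bit certificate system and a checker for each triple $(\rho,u,\pi)$. There is a randomized test that distinguishes $\mathcal N$ from $\mathcal Y$ with error at most $1/3$ on every input $x$. It chooses $k=2^{O(1+B/T)}$ checkers independently of $x$, and its answer depends on $x$ only through their values. If $T\ge32B$, one can take $k=1$.*

We first construct a test for a given distribution $\mu$ on $\mathcal N$. Let $\Pi_\rho(\mathbf x)$ be the lexicographically first element of $C_\rho(\mathbf x)$, or $\bot$ if the set is empty.

> **Test for the distribution $\mu$**
>
> 1. Draw $\rho$, a uniform index $J\in[T]$, and a prefix $U\sim\mu^{J-1}$.
> 2. With $V\sim\mu^{T-J}$, define
> $$P_x(\pi)=\Pr_V[\Pi_\rho(U,x,V)=\pi],\qquad A_x(\pi)=\Pr_V[\pi\in C_\rho(U,x,V)],$$
> where $A_x(\bot)=0$. Put $Q=\mathbb E_{X\sim\mu}P_X$.
> 3. Draw $\pi_1,\dots,\pi_k$ independently from $Q$.
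> 4. On input $x$, answer $\mathcal N$ exactly when
> $$Z=\frac1k\sum_{i=1}^k\frac{A_x(\pi_i)}{Q(\pi_i)}\ge\frac13 .$$

*Proof.* The distribution $Q$ does not depend on the input. For $\pi_i\ne\bot$, the value $A_x(\pi_i)$ is determined by the checker for $(\rho,U,\pi_i)$. So the test has the required form. Note also that $A_x(\pi)\ge P_x(\pi)$ for every $\pi\ne\bot$.

*Inputs in $\mathcal Y$.* For $x\in\mathcal Y$, the tuple $(U,x,V)$ is always large and is independent of $\rho$. Hence
$$\mathbb E Z\le\mathbb E\sum_\pi A_x(\pi)=\mathbb E\,|C_\rho(U,x,V)|\le\tfrac1{10}.$$
By Markov's inequality, the error is at most $3/10$.

*Inputs drawn from $\mu$.* Let $X_1,\dots,X_T$ be independent samples from $\mu$, and write $\Pi=\Pi_\rho(X_1,\dots,X_T)$. For $X\sim\mu$, the chain rule gives
$$\mathbb E\,\mathrm{KL}(P_X\|Q)=\frac1T\sum_{j=1}^T I(X_j;\Pi\mid\rho,X_{<j})\le\frac{\log(2^B+1)}T\le\eta, \tag{1}$$
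where $\eta=2B/T$. By Definition 2, $\mathbb E P_X(\bot)=\mathbb E Q(\bot)\le1/10$.

Suppose first that $T\ge32B$ and $k=1$. An error requires $\pi_1=\bot$ or $\pi_1\in E$, where $E=\{\pi:P_X(\pi)<Q(\pi)/3\}$. Since $Q(E)-P_X(E)\ge\frac23Q(E)$, we have $Q(E)\le\frac32\mathrm{TV}(P_X,Q)$. Here $\eta\le1/16$. By (1) and the inequalities of Pinsker and Jensen, the error is at most
$$\frac1{10}+\frac32\sqrt{\frac{\ln2}{32}}<\frac13 .$$

For general $T$, put $L=P_X/Q$ and $\Lambda=2^{50(\eta+1)}$, and take $k=\lceil400\Lambda\rceil$. Since $t\log(1/t)<1$ for $0<t<1$,
$$\mathbb E_{\pi\sim P_X}\max\{\log L(\pi),0\}\le\mathrm{KL}(P_X\|Q)+1.$$
Therefore (1) and Markov's inequality give $\mathbb E\,P_X(L>\Lambda)\le1/50$.

Let $G=\{\pi\ne\bot:L(\pi)\le\Lambda\}$ and $g=P_X(G)$. Then $\mathbb E(1-g)\le0.12$, so $\Pr[g<1/2]\le0.24$. Condition on $\rho,J,U,X$ with $g\ge1/2$. The variable
$$Z'=\frac1k\sum_{i=1}^k L(\pi_i)\mathbf 1[\pi_i\in G]$$
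is at most $Z$, has mean $g$, and has variance at most $\Lambda/k$. By Chebyshev's inequality, $\Pr[Z'<1/3]\le36\Lambda/k\le0.09$. The total error is at most $0.33$.

*Worst-case inputs.* Given any distribution on $\mathcal N\cup\mathcal Y$, let $\mu$ be its conditional distribution on $\mathcal N$, if that is defined. (Otherwise, always answer $\mathcal Y$.) The bounds above give average error at most $1/3$. So some deterministic test using $k$ checkers has average error at most $1/3$. Such tests compute only finitely many Boolean functions on $\mathcal N\cup\mathcal Y$. The minimax theorem now gives a distribution over them with error at most $1/3$ on every input. ∎

## 4 Pass Elimination in the Streaming Model

Fix $\tau\ge0$. Among the valid streams of length $m$, let
$$\mathcal N=\{x:f(x)\le\tau\},\qquad \mathcal Y=\{x:f(x)>2DT\tau\}.$$
Identify a tuple with the concatenation of its entries. By Definition 1, a small tuple has value at most $T\tau$. A large tuple has value greater than $2DT\tau-(T-1)\tau\ge DT\tau$. Thus

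> $(\ast)$ a correct $D$-approximation is at most $DT\tau$ on small tuples and exceeds $DT\tau$ on large tuples.

### 4.1 The One-Pass Algorithm

*Proof of Theorem 1.* A certificate is a sequence $\pi=(\sigma_1,\dots,\sigma_r)$ of states, so $B=S$. Let $\sigma_0$ be the initial state. To check $\pi$, run all $r$ passes in parallel, starting pass $i$ from $\sigma_{i-1}$. Accept if pass $i$ ends in $\sigma_i$ for every $i$, and the output associated with $\sigma_r$ is at most $DT\tau$.

By induction on $i$, the first condition holds exactly when $\pi$ is the true sequence of end-of-pass states. So $C_\rho(\mathbf x)$ has one element if the algorithm outputs at most $DT\tau$, and is empty otherwise. By $(\ast)$, this is a certificate system.

For $(\rho,u,\pi)$, let $\phi(x)$ be the $r$ states of the parallel run after it reads $ux$. The rest of the run depends on $x$ only through these states, so $\phi$ is a checker. The states after reading $u$ depend only on $(\rho,u,\pi)$. Hence $\phi(x)$ can be computed in one pass over $x$ with $S$ bits.

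Apply Lemma 2, making all choices of the test part of the public randomness. Running its $k$ checkers in parallel uses $kS$ bits, which proves part 1. Part 2 follows from Lemma 1. ∎

### 4.2 Multi-Pass Lower Bounds

*Proof of Corollary 1.* Suppose that $S=rs\le\Gamma/(64D)$, and take $T=32S$. Then $Tm\le\Gamma m$ and $2DT\le\Gamma$. Theorem 1 solves the one-pass problem with $S$ bits, so $S\ge R$. ∎

*Proof of Corollary 2.* The indicator function of the complement of $L$ is subadditive. Apply Corollary 1 with $\tau=0$, $D=1$, an even length $m_0=\Theta(m^{1/(1+c)})$, and $\Gamma=m/m_0$. Both terms in the minimum are $\Omega(m^{c/(1+c)})$. ∎

### 4.3 Annotated Streams

*Proof of Theorem 2.* Take $B=h$ and $T=32h$, and use annotations as certificates. Run $O(h)$ independent copies of the algorithm on the same annotation. Accept if a majority output an estimate that is at most $DT\tau$.

By $(\ast)$ and a Chernoff bound, some annotation for a small tuple is accepted with probability at least $9/10$. Each annotation for a large tuple is accepted with probability at most $2^{-h}/10$, so $\mathbb E|C_\rho|\le1/10$. The states of the copies after reading $ux$ form a checker, computable in one pass with $O(hv)$ bits. Apply Lemma 2 with $k=1$, and then Lemma 1. ∎

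## 5 One-Shot Protocols in the Message Passing Model

*Proof of Theorem 3.* Put $T=32b$. An input to $G^T$ is a tuple of $T$ inputs to $G$. Define $\mathcal N$ and $\mathcal Y$ as in Section 4, by applying $f$ to the sum of the vectors in an input to $G$. Then $(\ast)$ holds again.

A certificate $\pi$ is the sequence of all broadcasts, so $B=b$. Let every non-root vertex act as though the broadcasts were $\pi$. Accept if, on the resulting messages, the root would broadcast exactly $\pi$ and output at most $DT\tau$. By induction over the sweeps, only the true broadcast sequence can be accepted. This gives a certificate system.

As the checker for position $j$, take all messages that the root receives from the $j$th copy of $G$ when the broadcasts are $\pi$. Once $\pi$ is fixed, the $r$ messages of a vertex depend only on its own input and the $r$ messages of each child. The vertex can therefore send all its messages together. This computes the checker at the root of $G$ by a one-shot protocol with $rs$ bits per edge. Apply Lemmas 2 and 1. ∎

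## 6 Lower Bounds on the Loss in Approximation

### 6.1 A Covering Function

Fix $K,M\ge2$. A *node* is a string over $[M]$ of length less than $K$. An *item* is a pair $(v,c)$, where $v$ is a node and $c\in[M]$. Streams consist of items and blanks.

A word $z\in[M]^K$ *covers* $(v,c)$ if $v$ is a prefix of $z$ and the next letter of $z$ is not $c$. Let $\mathrm{cov}(x)$ be the least number of words that cover all items of $x$. This function is monotone and subadditive, and depends only on the set of items.

A node *occurs* if it is the first component of an item of $x$. A letter $c$ is *live at $v$* if $vc$ is a prefix of an occurring node. An occurring node with no live letter is *terminal*. Write $\ell$ for the number of terminal nodes. Every occurring node is a prefix of a terminal node, so at most $K\ell$ nodes occur.

**Lemma 3.** *Let $H$ be a set of occurring, non-terminal nodes such that:*

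1. *every $v\in H$ has a live letter $c$ for which $(v,c)$ occurs;*
2. *if $(v,c)$ occurs and $v$ is neither terminal nor in $H$, then a letter other than $c$ is live at $v$.*

*Then $\ell\le\mathrm{cov}(x)$, $|H|\le\mathrm{cov}(x)$, and $\mathrm{cov}(x)\le2\ell+|H|$. In particular, $\ell+|H|$ is within a factor of two of $\mathrm{cov}(x)$.*

*Proof.* No terminal node is a prefix of another, so their items need distinct words. This gives $\ell\le\mathrm{cov}(x)$.

Let $v\in H$, and let $c$ be as in condition 1. Since $c$ is live, every cover contains a word beginning with $vc$. To cover $(v,c)$, it also contains a word that continues $v$ with another letter. So $v$ is a branching node of the trie of the cover. A trie has no more branching nodes than leaves, so $|H|\le\mathrm{cov}(x)$.

For the last inequality, choose two words through each terminal node, with different next letters. These cover the items at terminal nodes. Whenever $c$ is live at $v$, some chosen word begins with $vc$. By condition 2, all items at nodes outside $H$ are therefore covered. One chosen word already passes through each $v\in H$. Adding another with a different next letter covers all items at $v$. ∎

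We will represent nodes by public random *fingerprints* of $O(\log(mK))$ bits. With probability $99/100$, these are distinct on all prefixes of the nodes occurring in a stream of length $m$. On reading an item, an algorithm can then test whether a stored node is a prefix of that item's node, and can read off the next letter.

**Lemma 4.** *On streams of length $m$, the function $\mathrm{cov}$ has a $4$-pass $16$-approximation using $O(K\log(mKM))$ bits.*

*Proof.* Let $F$ be the number of occurring nodes. In the first pass, apply a distinct elements algorithm [KNW] to the fingerprints. With probability $99/100$ and $O(\log(mK))$ bits, this gives $\tilde F\in[F,2F]$. If $\tilde F=0$, output zero.

Mark each node independently with probability $p=\min\{1,800K/\tilde F\}$, using the public randomness. In the second pass, store the marked nodes that occur. By Markov's inequality there are $O(K)$ of them with probability $99/100$. Abort otherwise.

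For a non-terminal node $v$, let $c(v)$ be the letter following $v$ in the first item whose node properly extends $v$. Put $H=\{v:(v,c(v))\text{ occurs}\}$. This set satisfies Lemma 3 and does not depend on the marks. For each stored node, the third pass finds $c(v)$ or learns that $v$ is terminal. The fourth pass decides whether $v\in H$.

Let $Y$ count the marked nodes that are terminal or in $H$. It is binomial with parameters $\ell+|H|$ and $p$. If $p=1$ the count is exact. Otherwise $\mathbb EY\ge400$, because $\tilde F\le2K\ell$. Chebyshev's inequality then puts $Y/p$ within a factor of two of $\ell+|H|$ with probability $99/100$. Output $4Y/p$. ∎

**Lemma 5.** *Distinguishing $\mathrm{cov}\le1$ from $\mathrm{cov}\ge K$ with probability $2/3$, in one pass over streams of length $KM$, requires at least $M/(18K^2)$ bits.*

*Proof.* Choose $z\in[M]^K$ uniformly. The stream has $K$ blocks of $M$ positions. Position $c$ of block $j$ contains $(z_{<j},c)$ if $a_{j,c}=1$, and is blank otherwise. In distribution $\mathcal H_i$, the bits $a_{j,c}$ are independent and uniform, except that $a_{j,z_j}=1$ for $j\le i$ and $a_{j,z_j}=0$ for $j>i$.

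Under $\mathcal H_0$, the word $z$ covers everything. Under $\mathcal H_K$, the stream contains $(z_{<j},z_j)$ for every $j$. A word covers this item exactly when its first disagreement with $z$ is at position $j$. So $K$ words are needed.

Compare $\mathcal H_{i-1}$ with $\mathcal H_i$. Fix $\rho$, $z_{<i}$, and the first $i-1$ blocks, which have the same law in both. The $s$-bit state $\Theta$ after block $i$ is a function of $a_i\in\{0,1\}^M$. For uniform $a_i$, let $\Delta_c$ be the total variation distance between the laws of $\Theta$ given $a_{i,c}=0$ and given $a_{i,c}=1$. Pinsker's inequality and the independence of the bits give
$$\sum_c\frac{\Delta_c^2}{2\ln2}\le\sum_c I(\Theta;a_{i,c})\le s.$$

Given $z_{\le i}$, the later blocks are independent of $a_i$ and have the same law in both distributions. So the probability of either answer changes by at most $\frac1M\sum_c\Delta_c\le\sqrt{2s/M}$. Summing over $i$ gives $1/3\le K\sqrt{2s/M}$. ∎

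*Proof of Theorem 4(a).* Combine Lemmas 4 and 5, using $M/K^2\ge\sqrt M$. ∎

### 6.2 Universes of Polynomial Size

*Proof of Theorem 4(b).* Items are now tuples $(j,c,a,y)\in[K]\times\mathbb F_q^3$. A word $z\in\mathbb F_q^K$ covers such an item if
$$z_j\ne c\qquad\text{and}\qquad y=\sum_{i<j}z_ia^{i-1}.$$
Let $f$ be the minimum of $K$ and the least size of a cover, with $f=K$ if there is no cover. This is monotone and subadditive.

For the lower bound, use the distributions of Lemma 5 with $M=q$. Replace each blank by $q$ blanks, and replace $(z_{<j},c)$ by the $q$ items $(j,c,a,\sum_{i<j}z_ia^{i-1})$, $a\in\mathbb F_q$. Under $\mathcal H_0$ we have $f\le1$.

Under $\mathcal H_K$, consider fewer than $K$ words. Some $j$ is not the first position at which any of them disagrees with $z$. Look at the $q$ items replacing $(z_{<j},z_j)$. A word that agrees with $z$ through position $j$ covers none of them. A word that disagrees earlier defines a different polynomial, so it covers fewer than $K$. Together the words cover fewer than $K^2\le q$ of these items. Hence $f=K$, and the proof of Lemma 5 gives $s\ge q/(18K^2)$.

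The upper bound uses iterative sampling, in the manner of Clarkson [Cla]. Maintain a list of words, initially empty. In each pass, use reservoir sampling to draw $O(K^2\log q)$ independent positions among those holding uncovered items. If there are none, output the length of the list. If the sample has no cover by fewer than $K$ words, output $K$, which equals $f$. Otherwise, add a minimum cover of the sample to the list. This adds at most $f$ words.

There are at most $q^{K^2}$ sets of fewer than $K$ words. By a union bound, with probability $9/10$ every added cover covers at least half of the remaining positions. So $O(\log q)$ passes suffice, and the final list has between $f$ and $O(f\log q)$ words. The sample and the list occupy $O(K^2\log^2q)$ bits. ∎

### 6.3 Monotone Norms

We use the following result of Verbin and Yu [VY], building on the Boolean Hidden Matching problem. Let $M$ be divisible by four. Alice has $u\in\{0,1\}^M$. Bob has a *key*: a perfect matching of $[M]$, with a bit $w_e$ on each edge $e=\{i,i'\}$. They are promised that the equations $u_i\oplus u_{i'}=w_e$ are all satisfied or all violated. Deciding which, with one randomized message from Alice to Bob, requires $\Omega(\sqrt M)$ bits.

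A public random permutation and a public random mask turn any input into a uniformly random input with the same answer. By repetition, distinguishing the two uniform distributions with advantage $\delta$ therefore requires $\Omega(\delta^2\sqrt M)$ bits.

*Proof of Theorem 4(c).* Let $K=2^d$, $M=2^K$ and $\Omega_0=([M]\times\{0,1\})^d$.

*The norm.* For an edge $e=\{i,i'\}$ of a key, call $e\times\{0,1\}$ a *cell*. Split it into the two *lines* $\{(i,a),(i',a\oplus w_e)\}$, $a\in\{0,1\}$. Taking $d$-fold products partitions $\Omega_0$ into cells, each consisting of $K$ lines. For a key $\kappa$ and $y\in\mathbb R^{\Omega_0}$, put
$$N_\kappa(y)=\sum_{\text{cells}}\ \max_{\text{lines }\lambda\text{ of the cell}}\ \sum_{\omega\in\lambda}|y_\omega| .$$

For $u\in\{0,1\}^M$, let $y^u$ be the indicator vector of $\{(i,u_i):i\in[M]\}^d$. Its support meets each cell in $K$ points. These form one line if $u$ satisfies the key, and lie on distinct lines if $u$ violates it. So $N_\kappa(y^u)$ is $M^d$ in the first case and $M^d/K$ in the second.

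A *node* is now a sequence of fewer than $K$ keys. A vector $\mathcal X$ has one block $\mathcal X_v\in\mathbb R^{\Omega_0}$ for each node $v$. Define
$$\mathrm{opt}=\max_{z_1,\dots,z_K}\sum_{j=1}^K N_{z_j}(\mathcal X_{z_{<j}}),\qquad \alpha=\max_v\|\mathcal X_v\|_1,\qquad \beta=\frac{\|\mathcal X\|_1}{K},$$
where the first maximum is over sequences of keys. Then $\|\mathcal X\|=\mathrm{opt}+\alpha+\beta$ is a monotone norm. Updates are unit increments.

*The lower bound.* Draw $K$ independent pairs $(u_j,z_j)$, and in the $j$th part of the stream insert $y^{u_j}$ into the block of $z_{<j}$. If all pairs are satisfied, then $\|\mathcal X\|\ge KM^d$.

Suppose all pairs are violated. A sequence of keys collects $M^d/K$ at each position before its first disagreement with $z$, at most $M^d$ at that position, and nothing afterwards. Thus $\mathrm{opt}\le2M^d$ and $\|\mathcal X\|\le4M^d$.

An approximation with factor below $K/4$ distinguishes these cases. Changing the pairs one at a time, it distinguishes two consecutive hybrids with advantage $\Omega(1/K)$. If they differ at position $j$, draw the earlier pairs publicly. Alice processes the first $j$ parts using $u_j$ and sends the state. Bob uses $z_j$ to generate the remaining parts. Hence $s=\Omega(\sqrt M/K^2)=2^{\Omega(K)}$.

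*The upper bound.* Choose $O(K)$ uniform stream positions as *guides* and $O(K^2\log K)$ as *tests*, all independently. For a node $v=(z_1,\dots,z_i)$, put
$$\mathrm{val}(v)=\sum_{j\le i}N_{z_j}(\mathcal X_{z_{<j}})\le\mathrm{opt}.$$

We claim that, with probability $99/100$, the node of some guide has value at least $\mathrm{opt}-\alpha-\beta$. Take an optimal sequence $z$, and let $j$ be the largest index with $\sum_{i\ge j}\|\mathcal X_{z_{<i}}\|_1\ge\beta$. If there is no such index, then $\mathrm{opt}<\beta$ and the claim is trivial. Otherwise, with the stated probability, some guide lands at a node $z_{<i}$ with $i\ge j$. Its value omits at most $\alpha$ at position $j$ and less than $\beta$ at later positions. This proves the claim.

The algorithm makes three passes:

1. Store the node fingerprint and the point of $\Omega_0$ for each test. Also run the Misra–Gries algorithm [MG] on the fingerprints with $K$ counters, obtaining $\hat\alpha\in[\alpha-\beta,\alpha]$.
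2. When a guide arrives, find the tests whose nodes are proper prefixes of its node. For each one, the next key of the guide determines a cell containing the test's point. Store this cell and its division into lines, using $O(d\log M)$ bits.
3. Count the updates on each line of each stored cell, within the block of the test's node.

For a guide and a test, let $\theta\in[0,1]$ be the fraction of the stored cell's mass on its heaviest line. Put $\theta=0$ if no cell was stored. For a guide at node $v$, the mean of $\theta$ over a uniform test is exactly $\mathrm{val}(v)/\|\mathcal X\|_1$. By Hoeffding's inequality, the tests estimate the values of all guides to within $\beta$ with probability $99/100$.

The largest estimate $\hat o$ therefore lies in $[\mathrm{opt}-\alpha-2\beta,\ \mathrm{opt}+\beta]$. The output $\hat o+2\hat\alpha+5\beta$ lies between $\|\mathcal X\|$ and $6\|\mathcal X\|$. The space is $K^{O(1)}$ bits. ∎

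## 7 Two-Way Communication on the Line Graph

*Proof of Theorem 5.* Let $K$ be a power of two, $M=K^3$ and $m=K^5$. Each player holds one item or a blank, and the function is $\mathrm{cov}$ from Section 6.1.

By Lemma 5, distinguishing $\mathrm{cov}\le1$ from $\mathrm{cov}>K-1$ in one pass over $K^4$ updates requires $K/18$ bits. Shorter streams can be padded with blanks. So Corollary 1, with $\Gamma=K-1$, gives $rs=\Omega(K/D)$.

For the protocol, we first define a set $H$. Let $I$ be a dyadic interval of players, and write $x[I]$ for its part of the input. Suppose that $v$ is terminal in one half of $I$ but is not terminal in $x[I]$. Let $c_I(v)$ be the letter following $v$ in the leftmost item of $I$ whose node properly extends $v$. Say that $v$ is *flagged at $I$* if $(v,c_I(v))$ occurs in $I$. Let $H$ be the set of nodes flagged at some interval.

Condition 1 of Lemma 3 is immediate. For condition 2, let a player hold $(v,c)$, where $v$ is non-terminal in $x$ and $v\notin H$. Take the smallest dyadic interval $I$ containing this player in which $v$ is non-terminal. Then $v$ is terminal in the half containing the player. Since $v$ is not flagged at $I$, the live letter $c_I(v)$ differs from $c$. Thus Lemma 3 applies.

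Put $\lambda=C\log m$ for a large constant $C$. For each $p\in\{1,\frac12,\dots,\frac1m\}$, mark nodes independently with probability $p$ and process the dyadic intervals from the bottom up. The leftmost player of $I$ obtains two lists of fingerprints:

- the marked terminal nodes of $x[I]$;
- the marked nodes flagged at $I$ or at a dyadic subinterval of $I$.

To compute these lists, first collect the lists of the two halves. Every terminal node of $x[I]$ is terminal in one of the halves. One round trip across $I$ determines which candidates remain terminal and finds $c_I(v)$ for the others. A second round trip determines which are flagged. If any resulting list has more than $\lambda$ entries, the run for $p$ fails, and this fact is passed upward.

Let $Y_p$ be the number of marked nodes that are terminal in $x$ or belong to $H$. A successful run computes $Y_p$. Output $4Y_p/p$ for the largest successful $p$.

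Let $p^*$ be the largest rate with $p^*\,\mathrm{cov}(x)\le\lambda/4$. It exists because $\mathrm{cov}(x)\le m$. By Lemma 3 and monotonicity, each list is the marked part of a fixed set of size at most $\mathrm{cov}(x)$. Chernoff and union bounds show that the run for $p^*$ succeeds with probability at least $99/100$.

For each $p\ge p^*$, either $p=1$ or $p(\ell+|H|)\ge\lambda/16$. So, with probability at least $99/100$, all the corresponding values $Y_p/p$ are within a factor of two of $\ell+|H|$. By Lemma 3, the output is a $16$-approximation.

For each rate, an edge lies in $O(\log m)$ dyadic intervals. For each interval it carries $O(\lambda)$ entries of $O(\log m)$ bits. There are $O(\log m)$ rates, so the total is $O(\log^4m)$ bits per edge. ∎
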